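\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=magenta]{hyperref}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newenvironment{restated}[1]
{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}
{\par\medskip}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Wone}{\textsf{W[1]}}
\newcommand{\FPT}{\textsf{FPT}}
\newcommand{\Clique}{\textsc{$k$-Clique}}
\newcommand{\Inter}{\textsc{$k$-SetIntersection}}
\newcommand{\Cover}{\textsc{$k$-MinCoverage}}
\newcommand{\LCS}{\textsc{$k$-LCS}}

\begin{document}

\title{Polynomial Inapproximability of Parameterized Set Intersection\\ and Longest Common Subsequence}
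\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ sets over a universe of size $n$ and an integer $k$, the \Inter{} problem asks for $k$ of the sets with the largest intersection. Lin \cite{Lin18} proved that it is \Wone-hard to approximate within a factor $n^{\Omega(1/\sqrt k)}$, whose exponent tends to zero as $k$ grows.

We show that \Inter{} is \Wone-hard to approximate within $n^{1/2-\varepsilon}$ for every $\varepsilon>0$. The main step is a lower bound of $2-\varepsilon$ for \Cover, the problem of finding $k$ sets with the smallest union.

We also determine the best exponent in a fixed-parameter approximation of the longest common subsequence of $k$ strings of length $n$. The ratio $n$ is trivial, and we prove that the ratio $n^{1-\varepsilon}$ is \Wone-hard for every $\varepsilon>0$. All our reductions are deterministic.
\end{abstract}

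\section{Introduction}
\label{sec:intro}

In the \Inter{} problem we are given at most $n$ subsets of $[n]$ and an integer $k$, and we must choose $k$ of the subsets so that their intersection is as large as possible. Equivalently, we look for $k$ vertices on one side of a bipartite graph that have the most common neighbors. Hardness of approximation is difficult to prove for this problem even when $k$ is unrestricted. Xavier \cite{Xav12} ruled out some polynomial ratio, assuming that \textsc{SAT} has no randomized subexponential-time algorithm.

The problem has played a central part in parameterized inapproximability. Call an algorithm an \emph{FPT-approximation} with ratio $\rho$ if it runs in time $f(k)n^{O(1)}$, for a computable function $f$, and returns a solution within a factor $\rho$ of the optimum. To prove that \textsc{$k$-Biclique} is \Wone-hard, Lin \cite{Lin18} showed that \Inter{} has no FPT-approximation with ratio $n^{\Omega(1/\sqrt k)}$ unless $\FPT=\Wone$. This gap was the starting point of the first inapproximability result for \textsc{$k$-DominatingSet} \cite{CL19} and of the hardness of \textsc{$k$-EvenSet} \cite{BBE21}.

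Later work improved the running time in Lin's bound. Bukh, Karthik and Narayanan \cite{BKN21} obtained tight time lower bounds under the Exponential Time Hypothesis and its strong form, for ratios that depend only on $k$. For the \emph{colored} version, in which one set is chosen from each of $k$ given families, gaps under $\FPT\ne\Wone$ follow from \cite{KLM19,KN21}. In all these results the ratio falls below $n^{0.01}$ once $k$ is large. Meanwhile, the recently announced refutations of the Exponential Time Hypothesis \cite{Ope26,MP26} have made lower bounds from $\FPT\ne\Wone$ more valuable, and 2026 has brought much stronger bounds of this kind for \textsc{$k$-SetCover} \cite{GR26,LZ26}. To our knowledge, the following question has remained open, even in the colored version.

\begin{center}
\emph{Is there an absolute constant $\delta>0$ such that\\ approximating \Inter{} within $n^{\delta}$ is \Wone-hard?}
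\end{center}

Our main theorem answers it for every $\delta<1/2$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, it is \Wone-hard to distinguish instances of \Inter{} with optimum at least $n^{1/2-\varepsilon}$ from instances with optimum at most $n^{\varepsilon}$.
\end{theorem}

The proof passes through \Cover{} (also called \textsc{Minimum $k$-Union}), in which the union of the $k$ chosen sets is to be minimized. Strong lower bounds for this problem are known under an average-case assumption on planted cliques \cite{MRS21}. We know of no earlier result that excludes even an FPT approximation scheme under $\FPT\ne\Wone$.

\begin{theorem}\label{thm:cover}
For every $\varepsilon>0$, it is \Wone-hard to approximate \Cover{} within a factor $2-\varepsilon$.
\end{theorem}

We also consider \LCS, the problem of finding a longest common subsequence of $k$ strings of length $n$. Its exact version is $\textsf{W}[t]$-hard for every $t$ \cite{BDFW95}. When the number of strings is unrestricted, it is as hard to approximate as \textsc{Clique} \cite{JL95}; see \cite{BCK20} for small alphabets. These reductions need a number of strings that grows with the input, so they do not apply to the parameter $k$. On the algorithmic side, Das and Saha \cite{DS22} gave approximations whose running time is about $n^{k/2}$. We show that an FPT algorithm cannot improve the exponent of the trivial ratio $n$ by any constant.

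\begin{theorem}\label{thm:lcs}
For every $\varepsilon>0$, it is \Wone-hard, with parameter $k$, to distinguish $k$ strings of length $n$ that have a common subsequence of length at least $n^{1-\varepsilon}$ from $k$ strings that have none longer than $n^{\varepsilon}$. The same gap is \Wone-hard for the colored version of \Inter.
\end{theorem}

\subsection{Our Techniques}

\noindent\textbf{From unions to intersections.}
We use Lin's threshold graph composition \cite{Lin18}, in the form explained in \cite{BKN21}. Take a bipartite graph with $N$ right vertices in which any $a$ left vertices have at least $N^{1-a/b}$ common neighbors, while any $b$ left vertices have very few. Replacing each set by its common neighborhood turns a gap of $a$ versus $b$ for unions into a gap of about $N^{1-a/b}$ for intersections. Lin applies this to the edges of a graph, with $a=k$ and $b=k+1$. A fixed power of $N$ requires $b/a$ to stay away from $1$, so our task is to create a constant gap for unions.

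\medskip
\noindent\textbf{From \Clique{} to gap \Cover.}
The edges of a $k$-clique cover $k$ vertices, and any other $\binom k2$ edges cover at least $k+1$. We turn this additive gap into a gap in dimension, where one extra unit multiplies the number of points. Each vertex $v$ receives a subspace $\Lambda_v$ of a space $E$ over $\F_q$. Any $k$ of these subspaces fit in a subspace of dimension $D$, and no $k+1$ of them do. For every edge $uv$ and all vectors $x_1,\dots,x_d\in E$ we create the set
\[
\Lambda_u+\Lambda_v+\langle x_1,\dots,x_d\rangle .
\]
A $k$-clique gives $\binom k2q^{Dd}$ of these sets inside a single subspace with $q^D$ points.

Two things are needed for this to work. First, $d$ must grow with $k$ while the number of sets stays polynomial, so a vector of $E$ may have only about $(\log n)/d$ bits. Shortening vectors, so that a local piece of a linear encoding takes only polynomially many values, is a technique of Lin \cite{Lin21} and of Lin, Ren, Sun and Wang \cite{LRSW22}, who used random linear maps for gap \Clique. We need a version in which sums of subspaces keep almost their full dimension, and we construct it deterministically.

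Second, the union of the chosen sets need not be a subspace. We show that if a set $X$ has noticeably fewer than $2q^D$ points, then all but a negligible number of the above sets that lie in $X$ lie in one subspace of dimension $D$. This is the heart of the proof. It uses the standard principle that approximate periods with small sumsets form a subgroup (see \cite[Chapter 2]{TV06}), and we prove the case we need. As a result, a graph that lacks a single edge of a $k$-clique must pay for almost a whole second subspace.

\medskip
\noindent\textbf{From \Clique{} to gap \LCS.}
For colored unions the gap can be any constant. This is a form of the Average Baby PIH of Liu, Chen, Li, Lin and Zheng \cite{LCL25}, which builds on \cite{GRS24}. We include a short proof of the form we use, based on composition with a Reed--Solomon code as in \cite{KN21,LCL25}. Our threshold graphs then give a gap of $N^{1-\varepsilon}$ for colored intersections, with only $N^{\varepsilon}$ sets in each family. We write each family as one string. A common subsequence can move from one set of a family to the next, but there are too few such moves to close the gap.

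\subsection{Organization of the Paper}
Section~\ref{sec:pre} defines the problems and states the two combinatorial tools. Section~\ref{sec:inter} proves Theorems~\ref{thm:main} and~\ref{thm:cover}, and Section~\ref{sec:lcs} proves Theorem~\ref{thm:lcs}. Section~\ref{sec:conclusion} lists some open questions. The construction behind both tools is in Appendix~\ref{app:blocks}.

\section{Preliminaries}
\label{sec:pre}

\subsection{Problems}

The parameter of each problem below is $k$.
\begin{itemize}
\item \Clique. Given a simple graph $G$, decide whether it has $k$ pairwise adjacent vertices.
\item \Cover. Given a family of subsets of a finite ground set, choose $k$ members whose union is smallest.
\item \Inter. Given a family of at most $n$ subsets of $[n]$, choose $k$ members whose intersection is largest.
\item \emph{Colored} \Cover{} and \Inter. The objectives are the same, but $k$ families are given and one member is chosen from each.
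\item \LCS. Given $k$ strings of length $n$ over an arbitrary alphabet, find a longest string that is a subsequence of all of them.
\end{itemize}
Families are indexed, so two members may be equal as sets. Remark~\ref{rem:distinct} shows that this makes no difference. If one of our reductions produces too few members for any choice to be possible, then its completeness shows that the input is a no-instance, and we output a fixed no-instance instead.

\subsection{Hypotheses}

Throughout, $f$ denotes a computable function that may change from one occurrence to the next. We rely on a single hypothesis, stated here through the \Wone-completeness of \Clique{} \cite{DF95}.

\begin{hypothesis}[$\FPT\ne\Wone$]
No algorithm decides \Clique{} on $n$-vertex graphs in time $f(k)n^{O(1)}$.
\end{hypothesis}

An \emph{FPT reduction} is a deterministic many-one reduction that runs in time $f(k)n^{O(1)}$ and whose output parameter is at most $f(k)$. A gap problem is \emph{\Wone-hard} if \Clique{} has an FPT reduction to it. In that case the hypothesis excludes every FPT-approximation whose ratio is smaller than the gap.

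\subsection{Nearly Independent Blocks}

The first tool assigns a block of vectors to each of $M$ objects, so that any $b$ blocks are close to linearly independent. The ambient space has only about $M^{1/d}$ points, and the length of a block does not depend on $M$.

\begin{lemma}\label{lem:blocks}
For all integers $b\ge2$ and $d\ge1$ there is a computable positive integer $p=p(b,d)$ with the following property. Put $m=(b+1)p$. Given a prime $q$ and an integer $M\ge1$, one can construct in time $f(q,b,d)M^{O(1)}$
\begin{itemize}
\item a finite field $\K$ of characteristic $q$ with $M\le|\K|^{md}\le q^{md}M$, and
\item for each $x\in[M]$, a list $L_x$ of $p$ vectors in $\K^m$,
\end{itemize}
such that for any distinct $x_1,\dots,x_b\in[M]$, the vectors in $L_{x_1},\dots,L_{x_b}$ have rank greater than $(b-1)p$ over $\K$. The exponent in the running time is an absolute constant.
\end{lemma}

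The proof is given in Appendix~\ref{app:blocks}.

\subsection{Threshold Graphs}

We describe a bipartite graph with left side $[M]$ by its neighborhoods $\Gamma(x)$. For $X\subseteq[M]$, let $\Gamma(X)=\bigcap_{x\in X}\Gamma(x)$. For any sets $S_1,\dots,S_k\subseteq[M]$ we have
\begin{equation}\label{eq:dual}
\Gamma(S_1)\cap\dots\cap\Gamma(S_k)=\Gamma(S_1\cup\dots\cup S_k).
\end{equation}
The threshold graphs of \cite{BKN21} are sharper than the ones below, but their construction is randomized.

\begin{lemma}\label{lem:threshold}
Given integers $b\ge2$ and $M\ge1$, one can construct in time $f(b)M^{O(1)}$ a set $U$ of size $N$, with $M\le N\le f(b)M$, and sets $\Gamma(x)\subseteq U$ for $x\in[M]$, such that for every $X\subseteq[M]$:
\begin{itemize}
\item $|\Gamma(X)|\ge N^{1-|X|/b}$;
\item if $|X|\ge b$, then $|\Gamma(X)|\le N^{2/b}$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:blocks} with $q=2$ and $d=1$. Let $U=\K^m$, so that $N=|\K|^{(b+1)p}$. Let $\Gamma(x)$ consist of the vectors orthogonal to all of $L_x$ under the standard bilinear form. Then $|\Gamma(X)|=|\K|^{m-\rho}$, where $\rho$ is the rank of the vectors in the lists $L_x$, $x\in X$. Since $\rho\le|X|p$, we get $|\Gamma(X)|\ge N^{1-|X|/(b+1)}\ge N^{1-|X|/b}$. If $|X|\ge b$, then $\rho>(b-1)p$, so $|\Gamma(X)|\le|\K|^{2p}\le N^{2/b}$.
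\end{proof}

\section{A Polynomial Lower Bound for Approximating \Inter}
\label{sec:inter}

\subsection{Reduction from \Clique{} to Gap \Cover}

\begin{theorem}\label{thm:reduction}
Fix $\eta\in(0,1/20]$ such that $1/\eta$ is an integer. There is an FPT reduction that maps an $n$-vertex graph $G$ and an integer $k\ge2$ to a family $\mathcal S$ of sets and integers $k'$ and $a$ with the following properties.
\begin{itemize}
\item The integers $k'$ and $a$ depend only on $k$ and $\eta$, and $a\ge1/\eta$.
\item (Completeness.) If $G$ has a $k$-clique, then some $k'$ members of $\mathcal S$ have a union of size at most $a$.
\item (Soundness.) If $G$ has no $k$-clique, then any $k'$ members of $\mathcal S$ have a union of size greater than $(2-17\eta)a$.
\end{itemize}
\end{theorem}

Let $V$ be the vertex set of $G$, identified with $[n]$. Let $q$ be the least prime that is at least $1/\eta$, and put $h=2/\eta$. Let $d$ be the least positive integer such that
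\begin{equation}\label{eq:d}
\frac{2k^2}{\eta^2}\,(4d+4)^{h+1}(1-\eta)^d<1 .
\end{equation}
Apply Lemma~\ref{lem:blocks} with $q$, $d$, $b=k+1$ and $M=n$. Regard $E=\K^m$ as a vector space over $\F_q$. In the rest of this subsection, subspaces, dimensions and spans $\langle\cdot\rangle$ are over $\F_q$. Put
\[
\Lambda_v=\langle L_v\rangle\quad(v\in V),\qquad D=kp,\qquad Q=q^D .
\]
Note that $\dim E\ge m>D$ and $\dim\Lambda_v\le p$. Vectors that are independent over $\K$ are also independent over $\F_q$. Hence Lemma~\ref{lem:blocks} gives the following property.
\begin{equation}\label{eq:few}
\text{A subspace of dimension $D$ contains $\Lambda_v$ for at most $k$ vertices $v$.}
\end{equation}

\noindent\textbf{Construction of the Family.}
Let $\omega=\lceil\eta Q/k\rceil$. The ground set is the disjoint union of $E$ and $V\times[\omega]$. For every edge $e=uv$ of $G$, write $\Lambda_e=\Lambda_u+\Lambda_v$. For every edge $e=uv$ and every tuple $\vec x=(x_1,\dots,x_d)\in E^d$, the family $\mathcal S$ has the member
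\[
S_{e,\vec x}=\bigl(\Lambda_e+\langle\vec x\rangle\bigr)\ \cup\ \bigl(\{u,v\}\times[\omega]\bigr).
\]
The second part will limit the number of vertices that a solution can use. Finally, set
\[
k'=\binom k2Q^d,\qquad a=Q+k\omega .
\]
We have $\eta Q\ge q^{D-1}\ge2^{k-1}\ge k$, so $k\omega\le\eta Q+k\le2\eta Q$. Therefore
\begin{equation}\label{eq:a}
1/\eta\le Q\le a\le(1+2\eta)Q .
\end{equation}
The numbers $d$, $p$, $m$, $Q$, $\omega$, $k'$ and $a$ depend only on $k$ and $\eta$. The family has at most $n^2|E|^d\le q^{md}n^3$ members, and the ground set has at most $q^{md}n+\omega n$ elements. So the construction is an FPT reduction.

\medskip
\noindent\textbf{Proof of Completeness.}
Let $C$ be a $k$-clique. The sum of the subspaces $\Lambda_v$, $v\in C$, has dimension at most $D$, so it lies in a subspace $W$ of dimension exactly $D$. Choose the members $S_{e,\vec x}$ in which $e$ is an edge of $C$ and $\vec x\in W^d$. There are $k'$ of them. Their union lies in $W\cup(C\times[\omega])$, which has size $a$.

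\medskip
\noindent\textbf{Proof of Soundness.}
Suppose that $G$ has no $k$-clique and that some $k'$ members have a union of size at most $(2-17\eta)a$. By \eqref{eq:a}, this size is at most $(2-13\eta)Q$. Let $X$ be the part of the union that lies in $E$, and put $T=(1-\eta)Q$. Then
\begin{equation}\label{eq:X}
|X|\le(2-13\eta)Q\le4T .
\end{equation}

Call a subspace \emph{heavy} if it has dimension $D$ and contains at least $T$ points of $X$. Two distinct heavy subspaces would share at most $Q/q\le\eta Q$ points. This would give $|X|\ge2T-\eta Q=(2-3\eta)Q$, contrary to \eqref{eq:X}. So there is at most one. Let $W$ be the heavy subspace if it exists, and any subspace of dimension $D$ otherwise. We will show that almost all chosen members have their linear part inside $W$.

For a subspace $\Lambda\subseteq X$, define its set of extensions
\[
\Ext(\Lambda)=\{x\in E:\ \Lambda+\langle x\rangle\subseteq X\}.
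\]
This set is contained in $X$, and it can only shrink when $\Lambda$ grows. The extensions that do not shrink it by much are
\[
B(\Lambda)=\bigl\{x\in\Ext(\Lambda):\ |\Ext(\Lambda+\langle x\rangle)|\ge|\Ext(\Lambda)|-\eta Q\bigr\}.
\]

\begin{lemma}\label{lem:stable}
If $\Lambda\subseteq X$ is a subspace and $|B(\Lambda)|\ge T$, then $\Lambda\subseteq W$.
\end{lemma}

\begin{proof}
Write $A=\Ext(\Lambda)$ and $B=B(\Lambda)$, and let $jB$ denote the sumset of $j$ copies of $B$. The definitions give $0\in\Lambda\subseteq B\subseteq A\subseteq X$ and $B=-B$.

We first show that the elements of $B$ are approximate periods of $A$. Let $x\in B$ and $y\in\Ext(\Lambda+\langle x\rangle)$. Both $\Lambda+\langle y\rangle$ and $\Lambda+\langle y+x\rangle$ lie in $\Lambda+\langle x,y\rangle\subseteq X$, so both $y$ and $y+x$ belong to $A$. Consequently
\[
|(A+x)\setminus A|\le|A|-|\Ext(\Lambda+\langle x\rangle)|\le\eta Q .
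\]
The function $z\mapsto|(A+z)\setminus A|$ is subadditive, because
\[
(A+z+z')\setminus A\ \subseteq\ \bigl((A+z+z')\setminus(A+z')\bigr)\cup\bigl((A+z')\setminus A\bigr).
\]
Hence $|(A+z)\cap A|\ge|A|-5\eta Q$ for every $z\in5B$.

Next we bound $|5B|$. We have $\sum_{z\in E}|(A+z)\cap A|=|A|^2$, and $|A|\ge T\ge10\eta Q$. Together with \eqref{eq:X}, this gives
\begin{equation}\label{eq:5B}
|5B|\le\frac{|A|^2}{|A|-5\eta Q}\le|A|+10\eta Q\le(2-3\eta)Q<2T\le2|B| .
\end{equation}

Now let $z\in4B$. The sets $B$ and $z+B$ both lie in $5B$, so they intersect by \eqref{eq:5B}. Thus $z\in B-B=2B$. It follows that $2B$ is closed under addition. As $q$ is prime, $2B$ is a subspace. Its size satisfies $Q/q<T\le|2B|\le|5B|<2Q$, so its dimension is $D$. It contains the subset $B$ of $X$, so it is heavy. Therefore $2B=W$, and $\Lambda\subseteq B\subseteq W$.
\end{proof}

\begin{lemma}\label{lem:outside}
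Let $\Lambda$ be a subspace that is not contained in $W$, and let $t\ge0$. At most $(4t+4)^hT^t$ tuples $\vec x\in E^t$ satisfy $\Lambda+\langle\vec x\rangle\subseteq X$.
\end{lemma}

\begin{proof}
For such a tuple, put $\Lambda^{(i)}=\Lambda+\langle x_1,\dots,x_i\rangle$ for $0\le i\le t$. Each $\Lambda^{(i)}$ lies in $X$ and not in $W$, so $|B(\Lambda^{(i)})|<T$ by Lemma~\ref{lem:stable}. Also $x_i\in\Ext(\Lambda^{(i-1)})$ for $1\le i\le t$.

Call the index $i$ a \emph{drop} if $x_i\notin B(\Lambda^{(i-1)})$. The sizes $|\Ext(\Lambda^{(i)})|$ are at most $2Q$ and never increase, and each drop lowers them by more than $\eta Q$. So there are at most $h$ drops, and the set of drops has at most $(t+1)^h$ possible values.

Fix this set and choose $x_1,\dots,x_t$ in order. There are at most $|X|\le4T$ choices at a drop, and fewer than $T$ at any other index. The total is at most $(t+1)^h4^hT^t$.
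\end{proof}

\begin{lemma}\label{lem:stray}
For every subspace $\Lambda$, at most $(4d+4)^{h+1}T^d$ tuples $\vec x\in E^d$ have the property that $\Lambda+\langle\vec x\rangle$ is contained in $X$ but not in $W$.
\end{lemma}

\begin{proof}
If $\Lambda\not\subseteq W$, apply Lemma~\ref{lem:outside} with $t=d$. Otherwise each such tuple has an entry $x_i\in X\setminus W$. There are $d$ choices for $i$ and at most $4T$ for $x_i$. By Lemma~\ref{lem:outside}, applied to $\Lambda+\langle x_i\rangle$ with $t=d-1$, there are at most $(4d)^hT^{d-1}$ choices for the other entries. The product is $(4d)^{h+1}T^d$.
\end{proof}

We can now count the chosen members $S_{e,\vec x}$. They are of two types.
\begin{description}
\item[Type 1: $\Lambda_e+\langle\vec x\rangle\subseteq W$.] By \eqref{eq:few}, at most $k$ vertices $v$ have $\Lambda_v\subseteq W$. Since $G$ has no $k$-clique, these vertices span at most $\binom k2-1$ edges, and $e$ is one of those edges. Moreover $\vec x\in W^d$. So there are at most $\bigl(\binom k2-1\bigr)Q^d$ members of this type.
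\item[Type 2: $\Lambda_e+\langle\vec x\rangle\not\subseteq W$.] Every vertex that is an endpoint of the edge of a chosen member contributes its own $\omega$ elements to the union. So there are at most $2Q/\omega\le2k/\eta$ such vertices, and at most $2k^2/\eta^2$ possible edges $e$. By Lemma~\ref{lem:stray} and \eqref{eq:d}, the number of members of this type is at most
\[
\frac{2k^2}{\eta^2}\,(4d+4)^{h+1}(1-\eta)^dQ^d<Q^d .
\]
\end{description}
In total there are fewer than $\binom k2Q^d=k'$ chosen members. This contradiction completes the proof of Theorem~\ref{thm:reduction}. \qed

\subsection{Putting Things Together}

Theorem~\ref{thm:cover} follows from Theorem~\ref{thm:reduction} by taking $17\eta\le\varepsilon$. Composing the same reduction with a threshold graph proves the main theorem.

\begin{restated}{thm:main}
For every $\varepsilon>0$, it is \Wone-hard to distinguish instances of \Inter{} with optimum at least $n^{1/2-\varepsilon}$ from instances with optimum at most $n^{\varepsilon}$.
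\end{restated}

\begin{proof}
Choose $\eta\le\min(1/20,\varepsilon/9)$ such that $1/\eta$ is an integer. Given $(G,k)$, let $\mathcal S$, $k'$ and $a$ be the output of Theorem~\ref{thm:reduction}. Let $M$ be the larger of the number of members of $\mathcal S$ and the size of its ground set, and identify the ground set with a subset of $[M]$. Apply Lemma~\ref{lem:threshold} with this $M$ and $b=\lceil(2-17\eta)a\rceil$.

The new instance is the family $(\Gamma(S))_{S\in\mathcal S}$, with parameter $k'$. It has at most $N$ members, over a universe of size $N$. Since $b$ depends only on $k$ and $\eta$, this is an FPT reduction.

If $G$ has a $k$-clique, then some $k'$ members of $\mathcal S$ have a union of size at most $a$. By \eqref{eq:dual}, their images have an intersection of size at least
\[
N^{1-a/b}\ge N^{1-1/(2-17\eta)}\ge N^{1/2-9\eta}\ge N^{1/2-\varepsilon}.
\]
If $G$ has no $k$-clique, then any $k'$ members have a union of size at least $b$, and $b\ge a\ge1/\eta$. Their images therefore have an intersection of size at most $N^{2/b}\le N^{2\eta}\le N^{\varepsilon}$.
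\end{proof}

We close the section with two remarks on the construction.

\begin{remark}[On repeated sets]\label{rem:distinct}
Theorems~\ref{thm:main} and~\ref{thm:cover} also hold for families of pairwise distinct sets. For \Inter, add a private element to every member. This at most doubles the universe and changes no intersection of two or more members. For \Cover, first replace every ground element by $k'/\eta$ copies, and then add the private elements. This changes the gap by a factor of at most $1+\eta$.
\end{remark}

\begin{remark}[On the factor $2$]
The analysis of our family cannot be improved. A graph without a $k$-clique may contain two disjoint sets of $k$ vertices, each spanning at least $\frac12\binom k2$ edges. One subspace of dimension $D$ for each of them then gives $k'$ members whose union has size at most $2a$.
\end{remark}

\section{$n^{1-\varepsilon}$-Ratio FPT Inapproximability of \LCS}
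\label{sec:lcs}

\subsection{Reduction from \Clique{} to Colored Gap \Cover}

As explained in the introduction, the next lemma is a variant of the main result of \cite{LCL25}.

\begin{lemma}\label{lem:colored}
For every fixed integer $c\ge1$, there is an FPT reduction that maps $(G,k)$ to families $\mathcal F_1,\dots,\mathcal F_{k'}$ over a common ground set and an integer $a$, with the following properties.
\begin{itemize}
\item The integers $k'\ge2$ and $a\ge1$ depend only on $k$ and $c$.
\item (Completeness.) If $G$ has a $k$-clique, then one can choose a member of each family so that the union has size at most $a$.
\item (Soundness.) If $G$ has no $k$-clique, then every such choice has a union of size greater than $ca$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $r=4c$. By adding vertices adjacent to all others and raising $k$ accordingly, we may assume that $k\ge2r$. Let $V$ be the vertex set of $G$, let $n=|V|$, and define
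\[
t=\binom k{2r},\qquad w=r^4tk,\qquad J=wt,\qquad a=2J .
\]
Let $s$ be the least prime that is at least $\max(J,n^{1/k})$. By Bertrand's postulate, $s^k\le(4J)^kn$. Assign distinct polynomials $g_v$ over $\F_s$, of degree less than $k$, to the vertices $v\in V$. Two of these polynomials agree on at most $k-1$ of the points $1,\dots,J$.

Let $I\subseteq[k]$ have size $2r$. An \emph{$I$-clique} is a map $\sigma\colon I\to V$ such that $\sigma(i)$ and $\sigma(i')$ are adjacent whenever $i\ne i'$. The ground set has two kinds of elements:
\begin{itemize}
\item a triple $(I,\sigma,z)$ for every such set $I$, every $I$-clique $\sigma$ and every $z\in[w]$;
\item a pair $(j,y)$ for every $j\in[J]$ and every $y\in\F_s^k$.
\end{itemize}
There is one family $\mathcal F_{I,j}$ for each $I$ and each $j\in[J]$, so $k'=tJ$. Its members are the sets
\[
\{(I,\sigma,z):z\in[w]\}\cup\{(j,y)\},
\]
where $\sigma$ is an $I$-clique and $y\in\F_s^k$ satisfies $y_i=g_{\sigma(i)}(j)$ for all $i\in I$. Each family has at most $n^{2r}s^k$ members, so this is an FPT reduction.

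\medskip
\noindent\textbf{Completeness.}
Let $v_1,\dots,v_k$ form a clique. In $\mathcal F_{I,j}$, choose the member given by $\sigma(i)=v_i$ for $i\in I$ and $y=(g_{v_1}(j),\dots,g_{v_k}(j))$. The union consists of $wt$ triples and $J$ pairs, so it has size $a$.

\medskip
\noindent\textbf{Soundness.}
Suppose that $G$ has no $k$-clique and that some choice has a union of size at most $ca=rJ/2$. Then at most $rJ/(2w)=rt/2$ distinct pairs $(I,\sigma)$ are used. Let $C$ be the set of vertices in the images of these maps $\sigma$, so that $|C|\le r^2t$.

Call $j\in[J]$ \emph{good} if $v\mapsto g_v(j)$ is injective on $C$. The number of other indices is at most $\binom{|C|}2(k-1)<r^4t^2k/2=J/2$. For each $j$, let $Y_j$ be the set of vectors $y$ such that $(j,y)$ is in the union. We claim that $|Y_j|>r$ for every good $j$. The union then has more than $rJ/2$ elements, which is a contradiction.

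To prove the claim, suppose that $j$ is good and $|Y_j|\le r$. For $y\in Y_j$ and $i\in[k]$, let $\varphi_y(i)$ be the unique vertex $v\in C$ with $g_v(j)=y_i$, if there is one. Since $G$ has no $k$-clique, for each $y\in Y_j$ there is a pair $P_y$ of distinct indices that $\varphi_y$ does not map to two adjacent vertices. Choose a set $I$ of size $2r$ that contains all the pairs $P_y$.

The member chosen from $\mathcal F_{I,j}$ is given by some $I$-clique $\sigma$ and some $y\in Y_j$. For every $i\in I$ we have $\sigma(i)\in C$ and $g_{\sigma(i)}(j)=y_i$, so $\varphi_y(i)=\sigma(i)$. Thus $\varphi_y$ maps $P_y$ to two adjacent vertices, contrary to the choice of $P_y$.
\end{proof}

\subsection{Reduction from Colored Gap \Cover{} to Gap \LCS}

\begin{restated}{thm:lcs}
For every $\varepsilon>0$, it is \Wone-hard, with parameter $k$, to distinguish $k$ strings of length $n$ that have a common subsequence of length at least $n^{1-\varepsilon}$ from $k$ strings that have none longer than $n^{\varepsilon}$. The same gap is \Wone-hard for the colored version of \Inter.
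\end{restated}

\begin{proof}
Fix an integer $c\ge\max(2,3/\varepsilon)$ and apply Lemma~\ref{lem:colored} to $(G,k)$. Let $R$ be the largest number of members in a family. Let $M$ be the larger of $(k'R)^c$ and the size of the ground set, and identify the ground set with a subset of $[M]$. Apply Lemma~\ref{lem:threshold} with this $M$ and $b=ca$. Since $c$ is a constant, this takes FPT time, and
\begin{equation}\label{eq:R}
k'R\le N^{1/c}.
\end{equation}
Replace every member $S$ of every family by $\Gamma(S)\subseteq U$. By \eqref{eq:dual} and Lemma~\ref{lem:threshold}, the following hold.
\begin{itemize}
\item If $G$ has a $k$-clique, then some choice of one set from each family has an intersection of size at least $N^{1-1/c}$.
\item Otherwise, every such choice has an intersection of size at most $N^{2/b}\le N^{2/c}$.
\end{itemize}
This proves the statement about colored \Inter.

Now fix a linear order on $U$. For each $S\in\mathcal F_i$, form a \emph{block} by listing the elements of $\Gamma(S)$ in increasing order. The $i$-th string is the concatenation of these blocks. We pad it to length $N'=RN$ with a letter that occurs in no other string. By \eqref{eq:R}, we have $N\le N'\le N^{1+1/c}$.

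\medskip
\noindent\textbf{Completeness.}
The intersection of the chosen sets, listed in increasing order, is a subsequence of one block in every string. Its length is at least
\[
N^{1-1/c}\ge(N')^{(c-1)/(c+1)}\ge(N')^{1-\varepsilon}.
\]

\noindent\textbf{Soundness.}
Take a common subsequence and fix an embedding of it in each string. It uses no padding letter. Label each of its positions by the $k'$-tuple of blocks into which that position is embedded. Every coordinate of the label is nondecreasing along the subsequence, so at most $1+k'(R-1)\le k'R$ labels occur.

No block repeats a letter. Hence the positions with a given label carry distinct letters, and these letters belong to all $k'$ sets named by the label. There are at most $N^{2/c}$ such letters. By \eqref{eq:R}, the length of the subsequence is at most
\[
k'R\cdot N^{2/c}\le N^{3/c}\le(N')^{\varepsilon}. \qedhere
\]
\end{proof}

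The subsequence in the completeness case is increasing, and the soundness bound applies to all common subsequences. So the same instances give the following.

\begin{corollary}
Unless $\FPT=\Wone$, for every $\varepsilon>0$, the longest common increasing subsequence of $k$ integer sequences of length $n$ has no FPT-approximation with ratio $n^{1-\varepsilon}$.
\end{corollary}

\section{Conclusion}
\label{sec:conclusion}

We have shown that approximating \Inter{} within a fixed polynomial factor is \Wone-hard, by first creating a constant gap for \Cover. For colored \Inter{} and for \LCS, the exponent $1-\varepsilon$ is the best possible. For the uncolored problem we do not know the right exponent. By the proof of Theorem~\ref{thm:main}, raising the gap in Theorem~\ref{thm:reduction} to a constant $\lambda$ would raise the exponent to $1-1/\lambda-\varepsilon$.

\medskip
\noindent\textbf{Question 1.} Is it \Wone-hard to approximate \Cover{} within a constant larger than $2$, or \Inter{} within $n^{1-\varepsilon}$?

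\medskip
Our hard instances of \LCS{} have a large alphabet, as any polynomial lower bound must. Over an alphabet of size $s$, repeating the best single letter gives the ratio $s$.

\medskip
\noindent\textbf{Question 2.} Over an alphabet of constant size, is it \Wone-hard to approximate \LCS{} within some constant factor larger than $1$?

\appendix

\section{Construction of Nearly Independent Blocks}
\label{app:blocks}

A greedy search over all of $[M]$ would take time about $M^b$. We therefore search over a small alphabet and extend the result with a Reed--Solomon code. Reducing the domain by a code before searching is a standard method of derandomization; see \cite{NSS95}.

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Define
\[
\delta=2b^4(b+1)d,\qquad p_0=2b\delta,\qquad m_0=(b+1)p_0,\qquad \ell=b^6 .
\]
Let $p=\ell p_0$. Then $m=(b+1)p=\ell m_0$ and $md=b^3\delta^2$.

Let $\K$ be the smallest field of characteristic $q$ whose size $\kappa$ satisfies $\kappa^{md}\ge M$. By minimality, $\kappa^{md}\le q^{md}M$. Let $\Sigma$ be the field with $\kappa^{\delta^2}$ elements, so that $|\Sigma|^{b^3}=\kappa^{md}\ge M$ and $|\Sigma|\ge2^{\delta^2}\ge\ell$. Both fields can be constructed by exhaustive search in time polynomial in their size.

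\medskip
\noindent\textbf{Blocks for the symbols.}
Go through the symbols $\sigma\in\Sigma$ in a fixed order. For each one, choose a list $A_\sigma$ of $p_0$ vectors in $\K^{m_0}$ with the following property. For every set $P$ of at most $b-1$ earlier symbols, adding $A_\sigma$ to the lists $A_\tau$, $\tau\in P$, increases their rank by more than $p_0-\delta$.

Such a list exists. To see this, fix $P$ and draw the $p_0$ vectors uniformly and independently, one at a time. Before each draw, the current span has dimension less than $bp_0$. So, whatever the earlier draws were, the new vector falls in this span with probability at most $\kappa^{bp_0-m_0}=\kappa^{-p_0}$. The property fails for $P$ only if this happens at least $\delta$ times, which has probability at most $2^{p_0}\kappa^{-\delta p_0}$. There are at most $|\Sigma|^{b-1}$ sets $P$. The total failure probability is therefore at most
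\[
\kappa^{(b-1)\delta^2}\cdot\kappa^{2b\delta}\cdot\kappa^{-2b\delta^2}=\kappa^{2b\delta-(b+1)\delta^2}<1 .
\]

We find each $A_\sigma$ by trying all lists against all sets $P$. The number of tests over all symbols is at most
\[
|\Sigma|\cdot\kappa^{m_0p_0}\cdot|\Sigma|^{b-1}=\kappa^{b\delta^2+4b^2(b+1)\delta^2}\le\kappa^{7b^3\delta^2}\le(q^{md}M)^7 .
\]
Each test consists of two rank computations, so the running time is as claimed.

Given any $b$ distinct symbols, add their lists in the order in which they were chosen. Each list increases the rank by more than $p_0-\delta$. So together they have rank greater than
\begin{equation}\label{eq:inner}
b(p_0-\delta)=bp_0\Bigl(1-\frac1{2b}\Bigr).
\end{equation}

\noindent\textbf{Blocks for the elements of $[M]$.}
Assign distinct polynomials $g_x$ over $\Sigma$, of degree less than $b^3$, to the elements $x\in[M]$. Fix distinct points $\alpha_1,\dots,\alpha_\ell\in\Sigma$, and write $\K^m$ as the direct sum of $\ell$ copies of $\K^{m_0}$. For each $j\in[\ell]$, place the vectors of $A_{g_x(\alpha_j)}$ in the $j$-th copy. Let $L_x$ be the resulting list of $\ell p_0=p$ vectors.

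Let $x_1,\dots,x_b$ be distinct. The number of indices $j$ at which two of the symbols $g_{x_1}(\alpha_j),\dots,g_{x_b}(\alpha_j)$ coincide is at most
\[
\binom b2(b^3-1)<\frac{b^5}2=\frac{\ell}{2b}.
\]
The bound \eqref{eq:inner} applies in every other copy, and ranks add over the direct sum. Hence the vectors in $L_{x_1},\dots,L_{x_b}$ have rank greater than
\[
\ell\Bigl(1-\frac1{2b}\Bigr)\cdot bp_0\Bigl(1-\frac1{2b}\Bigr)>bp\Bigl(1-\frac1b\Bigr)=(b-1)p . \qedhere
\]
\end{proof}

\end{document}
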